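\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\title{Massively Parallel Ruling Sets Made Faster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give faster \emph{deterministic} ruling set algorithms for Massively Parallel Computation (MPC) with strongly sublinear local memory.

\textbf{2-Ruling Set}: We compute a $2$-ruling set in $O(\log^{1/5} n\cdot\log\log n)$ rounds with optimal global space $O(n+m)$. The earlier deterministic bounds were $\tilde O(\log^{1/2}n)$, by Giliberti and Parsaeian [DISC'24], and $\tilde O(\log^{1/3}n)$ with superlinear global space, by Ji, Kothapalli, Pemmaraju, and Singh [ICDCN'25]. Our bound is also below the best \emph{randomized} bound for near-linear global space, which is $\tilde O(\log^{1/4}n)$. Along the way, we obtain a faster deterministic algorithm for maximal independent set.

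\textbf{3- and 4-Ruling Sets}: We compute a $4$-ruling set of any graph in $\poly(\log\log n)$ rounds, and a $3$-ruling set when the maximum degree is at most a small power of $n$. For every constant ruling distance, earlier algorithms for general graphs took $\log^{\Omega(1)}n$ rounds, even with randomness.
\end{abstract}

\section{Introduction}
This paper improves the deterministic parallel complexity of ruling sets. Let $G$ be a graph with $n$ vertices, $m$ edges, and maximum degree $\Delta$. A \emph{$\beta$-ruling set} of $G$ is an independent set that has a member within distance $\beta$ of every vertex. The case $\beta=1$ is the Maximal Independent Set (MIS) problem, and $\beta=2$ is its closest relaxation.

\subparagraph{MPC Model}
The input is spread over machines that work in synchronous rounds. In a round, a machine computes on its own data and then exchanges messages with the others, whose total size must fit in its local memory. This memory is $O(n)$ words in the \emph{linear} regime, and $O(n^\alpha)$ words, for any fixed $\alpha\in(0,1)$, in the \emph{sublinear} regime. The combined memory of all machines is the \emph{global space}.

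\subparagraph{Linear MPC}
Here the $2$-ruling set problem is settled. A constant-round randomized algorithm was given in \cite{CKPU23}, and \cite{GP24} made it deterministic.

\subparagraph{Sublinear MPC}
An MIS can be found deterministically in $O(\log\Delta+\log\log\log n)$ rounds \cite{CDP21a,CDP21b}, and in $O(\log\log\Delta+\log\log\log n)$ rounds if $\Delta=2^{\log^{o(1)}n}$ \cite{CDP21b}. For $2$-ruling sets, \cite{GP24} obtained $O(\sqrt{\log\Delta}\log\log\Delta+\log\log^*n)$ rounds with global space $O(n^{1+\eps}+m)$, and $O(\sqrt{\log\Delta}\log\log n)$ rounds with global space $O(n+m)$. With the larger space bound, \cite{JKPS25} then reached $O(\log^{1/3}\Delta\log\log\Delta+\log\log n)$ rounds. The randomized algorithms of \cite{KPP20} take $\tilde O(\log^{1/6}\Delta)$ rounds with superlinear global space and $\tilde O(\log^{1/4}\Delta)$ rounds with near-linear global space, where $\tilde O$ hides $\poly(\log\log n)$ factors. For larger constants $\beta$, the best exponents of $\log\Delta$ are $1/(2^\beta-1)$ deterministically \cite{JKPS25} and $1/(2^{\beta+1}-2)$ with randomness \cite{KPP20}.

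\subparagraph{Other Related Work}
The randomized bound for MIS in sublinear MPC is $\tilde O(\sqrt{\log\Delta})$ \cite{GU19}. Graphs of low arboricity admit much faster algorithms, both for MIS \cite{FGG23} and for $2$-ruling sets \cite{BLMU26}. In the LOCAL model, $2$-ruling sets take $O(\sqrt{\log n})$ randomized rounds \cite{KP12,Gha16}, whereas MIS needs $\Omega(\log n/\log\log n)$ rounds \cite{KS26}.

\subsection{Our Contribution}
All our algorithms are deterministic, uniform, and run in sublinear MPC. Below, $\eps>0$ is any constant and $\delta=\delta(\alpha,\eps)>0$ is a sufficiently small constant.

\subparagraph{2-Ruling Set}
Our main result lowers the exponent from $1/3$ to $1/5$ and removes the need for superlinear space.

\begin{theorem}\label{thm:main}
A $2$-ruling set can be computed in $O(\log^{1/5}n\cdot\log\log n)$ rounds with global space $O(n+m)$. With global space $O(n^{1+\eps}+m)$, the number of rounds is
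\[
O\Big(\min\Big\{\log^{1/5}n,\ 1+\frac{\log^{4/3}\Delta}{\log n}\Big\}\cdot\log\log n\Big).
\]
\end{theorem}

The first bound improves on the exponent $1/2$ of \cite{GP24} for linear global space, and on the randomized exponent $1/4$ of \cite{KPP20}. The second bound is always $O(\log^{2/9}\Delta\log\log\Delta+\log\log n)$, so it is never worse than that of \cite{JKPS25}. It is $O(\log\log n)$ for all $\Delta\le2^{\log^{3/4}n}$. We do not reach the exponent $1/6$ that \cite{KPP20} obtains by using both randomness and superlinear space.

\subparagraph{MIS}
One ingredient is an MIS algorithm that takes $o(\log\Delta)$ rounds throughout the range $\omega(\log\log n)\le\log\Delta\le o(\log n/\log\log n)$.

\begin{theorem}\label{thm:mis}
If $\Delta\le n^\delta$, an MIS can be computed in $O((1+\log^2\Delta/\log n)\log\log n)$ rounds with global space $O(n^{1+\eps}+m)$.
\end{theorem}

\subparagraph{3- and 4-Ruling Sets}
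For slightly larger ruling distances, the gain over both \cite{JKPS25} and the randomized bounds of \cite{KPP20} is exponential.

\begin{theorem}\label{thm:four}
A $4$-ruling set can be computed in $O((\log\log n)^4)$ rounds with global space $O(n+m)$. If $\Delta\le n^\delta$, a $3$-ruling set can be computed in $O((\log\log n)^3)$ rounds with global space $O(n^{1+\eps}+m)$.
\end{theorem}

\subsection{Ruling Sets: Technical Overview}

\subparagraph{Randomized Sparsification}
Following \cite{KP12}, one finds a dominating set that induces degree about $2^b$ and returns an MIS of it. The dominating set is built in $O(\log n/b)$ sampling steps. The algorithm of \cite{KPP20} draws the samples for $\Theta(\sqrt{\log n/b})$ steps in advance and simulates these steps together. This is delicate to derandomize, because a sample must represent a set of surviving vertices that is not yet known.

\subparagraph{Deterministic Sparsification}
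We postpone all sampling to the end of a batch. Within the batch we run a fractional process, a variant of the peeling of \cite{PR07}, on a weighted zig-zag product \cite{RVW02} of the graph with expanders. The product has low degree, and it approximates the loads of the original graph for \emph{every} bounded weight vector. Adaptivity is therefore harmless. Each batch also shrinks the number of edges, and the freed space pays for longer batches, as in \cite{ASS18,FGG23}. The total cost is $\tilde O(\sqrt{\log n/b})$ rounds.

\subparagraph{Deterministic Shattering}
At degree $D=2^b$, a step of Ghaffari's MIS algorithm \cite{Gha16} needs only $O(b)$ random bits, so $\Theta(\log n/b)$ steps can be derandomized at once. To benefit, we must stop after about $b$ steps rather than $\log n$. Randomized algorithms do so through shattering \cite{BEPS16}, whose usual proof fails under limited independence \cite{CPS17,FGG23}. We prove a substitute. If balls of radius $r$ have at most $D^{28}$ vertices, then $O(b)$ steps leave at most $D^{14}$ vertices in almost all of them. The hypothesis then holds for radius $2r$. After $O(\log\log n)$ doublings, a machine sees far enough to run a deterministic LOCAL algorithm. This costs $\tilde O(1+b^2/\log n)$ rounds, and $b=\log^{3/5}n$ balances the two parts.

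\subparagraph{Reducing the Growth}
For Theorem~\ref{thm:four}, we cluster the graph around a dominating set of degree $D$. We show that every cluster with more than $\poly(D)$ adjacent clusters can be ruled at distance $3$ right away. In what remains, balls grow by a factor of only $\poly(D)$ per hop. Hence a machine can simulate the \emph{entire} construction of a dominating set of degree $\sqrt D$, and we iterate.

\subparagraph{Further Comparison}
The closest work is \cite{JKPS25}, which derandomizes \cite{KPP20} by fixing the randomness for a batch of future iterations. Our rounding lemma is a weighted form of the gradual subsampling of \cite{GP24}. It also uses the chunking of \cite{CDP21a} and the gradually increasing independence of \cite{CRSW13}; see \cite{CDMV26} for related hitting sets. Ghaffari's algorithm was analyzed under limited independence in \cite{CPS17}. The idea that a vertex with many candidates nearby is easy to rule appears in \cite{CKPU23,BLMU26}.

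\section{Preliminaries}
Logarithms are binary. The symbols $n,m$ always refer to the input graph, and $n$ is assumed large. We write $N[X]$ for the closed neighborhood of $X$, and $p(X)=\sum_{x\in X}p(x)$. \emph{Extra space} means global space beyond $O(n+m)$. Hidden constants may depend on $\alpha$ and $\eps$. Those in the exponents of space bounds do not depend on $\delta$, so we may assume $n^{O(\delta)}\le n^{\min\{\alpha,\eps\}}$.

\subparagraph{Primitives in MPC}
Sorting and prefix sums take $O(1)$ rounds \cite{GSZ11}. Hence so do aggregation and table lookups, in space proportional to the data returned. Suppose that all balls of radius $2r$ in a graph, or out-balls in a digraph, have at most $K\le n^{O(\delta)}$ vertices. Then \emph{graph exponentiation} \cite{LW10} collects all balls of radius $r$ in $O(\log 2r)$ rounds, with $K^{O(1)}$ words per vertex.

A graph with an orientation of out-degree $k$ has arboricity at most $2k$. We handle such graphs with the following result.

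\begin{lemma}[Theorems 1.1 and 1.3 of \cite{FGG23}]\label{lem:fgg}
There is a constant $c_0\ge1$ such that, for a subgraph $H$ of $G$ of arboricity at most $\lambda$, where $\lambda\ge2$, one can compute deterministically, with global space $O(n+m)$:
\begin{enumerate}
\item[(a)] in $O(\log\log n)$ rounds, an independent set $I$ such that $H-N[I]$ has maximum degree at most $\lambda^{c_0}$;
\item[(b)] in $O(\log\lambda\cdot\log\log n)$ rounds, an MIS of $H$.
\end{enumerate}
\end{lemma}

\subparagraph{Derandomization Framework}
To \emph{mark} an item $z$ with probability $2^{-j}$, we give it $j$ bits of its own and test whether all are zero. The indicator of this event is $X_z$. The bits come from the following generator.

\begin{lemma}[\cite{NN93}]\label{lem:nn}
There is an explicit generator that stretches a seed of length $O(k+\log\log n+\log(1/\zeta))$ to $\poly(n)$ bits, any $k$ of which are within statistical distance $\zeta$ of uniform.
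\end{lemma}

Consider a polynomial in the $X_z$ whose monomials each depend on at most $k$ bits, and whose coefficients have total absolute value $\Lambda$. Using the generator changes its expectation by at most $\Lambda\zeta$.

We also use the distributed method of conditional expectations \cite{CPS17,CDP21a}. Suppose that an objective depends on a seed of $O(\log n)$ bits, and is a sum of integers of $\log^{O(1)}n$ bits, each of which some machine can evaluate for any seed. Then $O(1)$ rounds, with no further space, find a seed for which the objective is at most its mean.

Together, these tools make polynomially many sums concentrate at once. A \emph{test} with parameter $g\in[\log n,n]$ is a sum $Y=Y_1+\dots+Y_\nu$ stored on one machine. The $Y_i$ are polynomials of degree at most two in disjoint sets of marks, each having at most $\kappa$ monomials, with coefficients $\pm1$. We require $\nu,\kappa\le g^{O(1)}$, and that the marks involved have probability at least $g^{-O(1)}$.

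\begin{lemma}\label{lem:tests}
Given $\poly(n)$ tests, one can choose the marks in $O(1)$ rounds so that each test satisfies $|Y-\E Y|\le g\kappa\sqrt\nu$. Here $\E Y$ is the mean under independent marks.
\end{lemma}
\begin{proof}
Fix a test. Let $k$ be the least even integer with $g^k\ge n^c$, for a large constant $c$. Then $k\le g$ and $g^k=n^{O(1)}$. Each $Y_i$ ranges over an interval of length at most $\kappa$. Under independent marks, symmetrization and Khintchine's inequality thus give $\E(Y-\E Y)^k\le(k\nu)^{k/2}\kappa^k$.

The coefficients of $(Y-\E Y)^k$ have total absolute value at most $(2\nu\kappa)^k=n^{O(1)}$, and each monomial depends on $O(k\log g)=O(\log n)$ bits. So Lemma~\ref{lem:nn}, with a seed of $O(\log n)$ bits, raises this moment by at most $1$. By Markov's inequality, the test fails with probability at most $2(k/g^2)^{k/2}\le2n^{-c/2}$. The expected number of failed tests is below one, and conditional expectations find a seed with no failure.
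\end{proof}

Repeating this step turns fractional solutions into integral ones.

\begin{lemma}[Rounding]\label{lem:round}
Consider $\poly(n)$ items with weights $p(z)\ge n^{-O(1)}$, and a family of $\poly(n)$ sets of items. In $O(\log\log n)$ rounds, with space linear in this input, one can select a set $Z$ of items such that every set $A$ of the family satisfies
\[
|A\cap Z|\le4(1+p(A))\log^{15}n,\qquad\text{and}\qquad A\cap Z\neq\emptyset\ \text{ if }p(A)\ge1/2.
\]
\end{lemma}
\begin{proof}
Cap the weights at $1$ and round them up to powers of two, obtaining weights $q$. Then $q(A)\le2p(A)$, and $p(A)\ge1/2$ implies $q(A)\ge1/2$. Let $K_0=\log^{15}n$. For a power of two $K>K_0$, let $g_K$ be the largest power of two not exceeding $\min\{K,n^\alpha\}^{1/14}$. Note that $g_K\ge\log n$.

In one step, every item of weight $1/K$ with $K>K_0$ is marked with probability $1/g_K$. If it is marked, its weight is multiplied by $g_K$, and otherwise it is deleted. To choose the marks, split the items of weight $1/K$ in each set $A$ into chunks of size $g_K^6$ and one smaller remainder. Lemma~\ref{lem:tests} ensures that each chunk has $g_K^5\pm g_K^4$ marks, so its weight changes by a factor within $1\pm1/\log n$. A remainder weighs at most $g_K^7/K\le K^{-1/2}$ both before and after the step, and these bounds sum to less than $1/\log n$ over all $K$. Therefore $1+q(A)$ changes by a factor within $1\pm1/\log n$.

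After $O(\log\log n)$ steps, all remaining items weigh at least $1/K_0$. Let $Z$ consist of them. Each quantity $1+q(A)$ has changed by a factor $1\pm o(1)$ overall, which gives both claims.
\end{proof}

\section{Deterministic MIS in Sublinear MPC}\label{sec:mis}
In this section, $H$ is a subgraph of $G$ with $h$ vertices and maximum degree at most $D=2^b$, where $b$ is an integer and $D\ge\log n$. We also fix an integer $s\ge1$ with $D^s\le n^\delta$.

\subsection{The Algorithm}
The basic step is that of \cite{Gha16}, with different constants and a floor on the probabilities. Each alive vertex $u$ holds a power of two $p(u)\in[p_{\min},1/4]$, where $p_{\min}=1/(128D)$. Let $\mu(u)$ be the sum of $p$ over the alive neighbors of $u$.

\begin{definition}[Light and Golden Vertices]
An alive vertex $u$ is \emph{light} if $\mu(u)\le1/4$. It is \emph{golden} if the values $p$ of the light vertices in $N[u]$ sum to at least $1/128$.
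\end{definition}

\subparagraph{Step}
Mark each alive vertex $u$ with probability $p(u)$. Marked vertices without a marked neighbor join the independent set, and they and their neighbors die. A survivor that was light sets $p\gets\min\{2p,1/4\}$. Every other survivor sets $p\gets\max\{p/2,p_{\min}\}$.

\subparagraph{Phase}
A phase has a radius $r$. At its start, each vertex $v$ of the current graph holds its radius-$r$ ball $B(v)$, and $|B(v)|\le D^{28}$. Set all $p(u)=1/4$ and run $T$ steps, with marks chosen as described below. Then delete the dead vertices, and \emph{set aside} every $v$ for which $B(v)$ still has more than $D^{14}$ alive vertices.

In the graph that remains, balls of radius $r$ have at most $D^{14}$ vertices. Balls of radius $2r$ thus have at most $D^{28}$ vertices, and we collect them in $O(1)$ rounds for the next phase.

\subparagraph{Pass}
Run phases with $r=1,2,4,\dots$ until $r$ exceeds the $\log^{O(1)}n$ running time of the deterministic distributed MIS algorithm of \cite{RG20}. This takes $O(\log\log n)$ phases. Each remaining vertex then simulates that algorithm inside its ball. At the end, only vertices that were set aside can be undominated.

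\subsection{Analysis}
We first express Ghaffari's count of golden rounds as a potential. For an alive vertex, put
\[
\hat\mu(u)=\max\{1,8\mu(u)\},\qquad\psi(u)=\big\lceil\log(\hat\mu(u)^3/p(u))\big\rceil .
\]
Since $\hat\mu(u)\le2D$, we have $0\le\psi(u)\le5b$. Primes denote values after a step.

\begin{lemma}\label{lem:psi}
If $u$ survives a step, then $\psi'(u)\le\psi(u)+4$. If moreover $u$ was not golden, then $\psi'(u)\le\psi(u)-1$.
\end{lemma}
\begin{proof}
The first claim follows from $\mu'\le2\mu$ and $p'\ge p/2$. Suppose $u$ is not golden. Its light neighbors contribute at most $2/128$ to $\mu'$, and its other neighbors contribute at most $\mu/2+Dp_{\min}$. So $\mu'\le\mu/2+3/128$.

If $\mu>1/4$, this gives $\hat\mu'\le\frac{19}{32}\hat\mu$, and $\hat\mu^3/p$ is multiplied by at most $2(19/32)^3<1/2$. If $\mu\le1/4$, then $u$ is light, so $p(u)<1/128$ and $p(u)$ doubles. In this case $\hat\mu'\le\max\{1,\hat\mu/2+3/16\}\le\hat\mu$.
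\end{proof}

We next measure the progress of a whole ball. Let $\theta=1+2^{-12}$ and $W(u)=\theta^{\psi(u)}$, so that $1\le W(u)\le D$. For each vertex $v$ present at the start of the phase, let $Z_v$ be the sum of $W$ over the alive vertices of $B(v)$. We say that $v$ \emph{stalls} in a step if $Z_v\ge D^{14}$ and $Z_v'>(1-2^{-14})Z_v$. A second moment suffices to show that this is rare.

\begin{lemma}\label{lem:stall}
Draw the marks of a step from Lemma~\ref{lem:nn}, with a seed of $O(b)$ bits. From any state, each vertex $v$ stalls with probability at most $1/D$.
\end{lemma}
\begin{proof}
Assume $Z=Z_v\ge D^{14}$. For each golden $u\in B(v)$, take a minimal set $A_u\subseteq N[u]$ of light vertices with $p(A_u)\ge1/128$. By minimality, $p(A_u)\le1/4$. With sums ranging over alive vertices, define
\[
Y_u=\sum_{a\in A_u}X_a\Big(1-\sum_{z\in(N(a)\cup A_u)\setminus\{a\}}X_z\Big).
\]
A summand is positive only if $a$ is the sole marked vertex of $A_u$ and has no marked neighbor. Thus $Y_u$ is at most the indicator that $u$ dies. Put $Y=\sum W(u)Y_u$ and $Z^g=\sum W(u)$, both over golden $u\in B(v)$. By Lemma~\ref{lem:psi},
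\[
Z'\le\theta^{-1}(Z-Z^g)+\theta^4(Z^g-Y).
\]
Under independent marks, $\E Y_u\ge p(A_u)(1-\frac14-\frac14)\ge2^{-8}$, so the mean $\bar Y$ of $Y$ is at least $2^{-8}Z^g$. Also $\theta^4(1-2^{-8})\le\theta^{-1}\le1-2^{-13}$. Hence $Y\ge\bar Y-2^{-15}Z$ implies
\[
Z'\le(\theta^{-1}+2^{-15}\theta^4)Z\le(1-2^{-14})Z.
\]

It remains to bound the deviation of $Y$. We have $|Y_u|\le D^3$. Moreover, $Y_u$ involves only marks within distance two of $u$, so it shares marks with at most $D^5$ of the variables $Y_{u'}$. Under independent marks,
\[
\E(Y-\bar Y)^2\le\sum_uW(u)\cdot D^5\cdot D\cdot D^6\le D^{12}Z.
\]
The polynomial $(Y-\bar Y)^2$ has total absolute coefficient $D^{O(1)}$, and its monomials depend on $O(b)$ bits each. As $\log\log n\le b$, a seed of $O(b)$ bits changes its expectation by at most $1$. So $v$ stalls with probability at most $2^{30}(D^{12}Z+1)/Z^2\le2^{31}D^{-2}\le1/D$.
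\end{proof}

A ball that stays large must stall in a constant fraction of the steps. An exponential estimator keeps such balls rare, even though we fix the seeds only $s$ steps at a time.

\begin{lemma}\label{lem:pass}
Let $2^{20}b\le T=O(\log n)$. A pass can be performed deterministically in $O((1+T/s)\log\log n)$ rounds so that at most $hD^{-T/50}$ vertices remain undominated. It uses extra space $hD^{c_1s}$, for an integer constant $c_1\ge1$ that does not depend on $T$.
\end{lemma}
\begin{proof}
Within a phase, let $j(v)$ count the stalls of $v$ so far, and put $\Phi=\sum_vD^{j(v)}$. Initially $\Phi\le h$. By Lemma~\ref{lem:stall}, a step with a fresh seed at most doubles $\Phi$ in expectation.

The seeds of $s$ steps have $O(sb)=O(\log n)$ bits in total. Given these seeds, the stalls of $v$ during those steps are determined by the current state within distance $3s$ of $B(v)$, which occupies $D^{O(s)}$ words. We collect the radius-$3s$ balls of $H$ once per pass, after which the machine of $v$ can look up this state in $O(1)$ rounds. Conditional expectations therefore execute any $s'\le s$ steps in $O(1)$ rounds while multiplying $\Phi$ by at most $2^{s'}$. The phase takes $O(1+T/s)$ rounds and ends with $\Phi\le h2^T$.

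Suppose $v$ is set aside, and let $j=j(v)$. Then $Z_v\ge D^{14}$ throughout the phase. Initially $Z_v\le D^{29}$, and a stall multiplies $Z_v$ by at most $\theta^4$. Thus
\[
1\le D^{29}\,\theta^{4j}(1-2^{-14})^{T-j}\le D^{29}\exp\big(2^{-14}(17j-T)\big).
\]
It follows that $17j\ge T-2^{19}b\ge T/2$. So a phase sets aside at most $h2^TD^{-T/34}$ vertices. There are at most $D$ phases, and $D\cdot2^TD^{-T/34}\le D^{-T/50}$ because $b$ is large.
\end{proof}

The leftover vertices are so few that the next pass can afford a larger $s$.

\begin{lemma}\label{lem:mis}
An MIS of $H$ can be computed with extra space $hD^{O(s)}$ in
$O\big(\big(\frac bs+\log\frac{\log n}{sb}\big)\log\log n\big)$ rounds.
\end{lemma}
\begin{proof}
Run a pass with $T=2^{20}b+50c_1s$. It takes $O((1+b/s)\log\log n)$ rounds and leaves at most $hD^{-c_1s}$ undominated vertices. On the graph they induce, a pass with parameter $2s$ fits in the same space. Keep doubling $s$ as long as $D^s\le n^\delta$ continues to hold. After that, each pass shrinks the graph by a factor of at least $n^{\delta/2}$, so $O(1)$ more passes finish. The terms $b/s$ sum geometrically.
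\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mis}]
Let $D$ be $\max\{\Delta,\log n\}$ rounded up to a power of two, and apply Lemma~\ref{lem:mis} with $s=\lfloor\delta\log n/b\rfloor$. We have $s\ge1$ if the constant in the theorem is taken to be half the one used here.
\end{proof}

\section{Deterministic 2-Ruling Set with Linear Global Space}\label{sec:two}
An MIS of $H[C]$ is within distance two of all of $N[C]$. Our task is thus to find sets $C$ of low arboricity that dominate much of the graph.

We begin with a plain peeling, which suffices when balls are small. Let $H$ have maximum degree at most $\Delta\le n$, and let $f\ge2$. Define
\[
V_0=V(H),\qquad V_{t+1}=\{v\in V_t:\ |N[v]\cap V_t|<(\Delta+1)/f^{t+1}\}.
\]
Each step is one LOCAL round, and $V_\ell=\emptyset$ for $\ell=\lceil\log_f(\Delta+1)\rceil$.

\begin{lemma}\label{lem:peel}
Given the sets $V_t$, a dominating set $C$ of $H$ such that $H[C]$ has arboricity at most $f\log^{17}n$ can be computed in $O(\log\log n)$ rounds and linear space.
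\end{lemma}
\begin{proof}
Let $t(v)$ be the last index $t$ with $v\in V_t$, and put $p(v)=f^{t(v)+1}/(\Delta+1)$. Since $v\notin V_{t(v)+1}$, we have $p(N[v])\ge1$. Let $A^+(v)$ consist of the neighbors $w$ with $t(w)\le t(v)$. For each $t\le t(v)$, the vertex $v$ has at most $(\Delta+1)/f^t$ neighbors in $V_t$, so those with $t(w)=t$ weigh at most $f$ in total. Hence $p(A^+(v))\le f\ell$.

Apply Lemma~\ref{lem:round} to all sets $N[v]$ and $A^+(v)$. The selected set $C$ is dominating. Orienting each edge of $H[C]$ toward an endpoint of smallest $t(\cdot)$ gives out-degree at most $4(1+f\ell)\log^{15}n$.
\end{proof}

For general graphs we need a version that can be compressed. The next lemma performs $\ell$ steps at once, with no assumption on the degrees.

\begin{lemma}[Batch]\label{lem:batch}
Let $f\ge32$ be a power of two, let $\ell\ge1$ be an integer, and put $F=f^\ell$. Suppose $F^\ell\le n^\delta$. Given a subgraph $H$ with $m_H$ edges, one can compute, in $O(\log\log n)$ rounds and extra space $m_HF^{O(\ell)}$, a set $C$ such that $H[C]$ has arboricity at most $f\log^{17}n$ and $H-N[C]$ has at most $m_H/\sqrt F$ edges.
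\end{lemma}

\subsection{The Algorithm}
Isolated vertices join $C$ and are ignored from now on. Let $d(v)$ be the degree of $v$ rounded up to a power of two. Replace $v$ by a \emph{cloud} of $d(v)$ \emph{slots}: one slot $(v,w)$ for each neighbor $w$, and dummy slots for the rest. There are at most $4m_H$ slots. For a vector $x$ on the slots, $\bar x(v)$ denotes its average over the cloud of $v$. We use three nonnegative matrices on the slots, and $\|\cdot\|$ denotes the Euclidean or spectral norm.
\begin{itemize}
\item $J$ replaces each entry of a vector by its cloud average.
\item $P$ is symmetric and stochastic, has $F^{O(1)}$ nonzero entries per row, and satisfies $\|P-J\|\le F^{-5}$.
\item $R$ crosses edges: $(Rx)(v,w)=\min\{F,d(v)/d(w)\}\cdot x(w,v)$, and $Rx$ is zero on dummy slots.
\end{itemize}
The matrix $P$ acts on each cloud separately. The Margulis--Gabber--Galil graph on $\mathbb Z_q^2$ is $8$-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2<8$ \cite[Section 8]{HLW06}. On a cloud of size $q^2$, we use a $\Theta(\log F)$-th power of its walk matrix. On a cloud of size $2q^2$, we tensor this power with the $2\times2$ averaging matrix.

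Put $M=JRJ$ and $\widetilde M=PRP$. The vector $Mx$ is constant on each cloud, with value
\begin{equation}\label{eq:load}
(Mx)(v)=\sum_{w\in N(v)}\min\Big\{\frac F{d(v)},\frac1{d(w)}\Big\}\,\bar x(w).
\end{equation}
We think of this as the load of $v$, and of $\widetilde Mx$ as a sparse estimate of it.

\subparagraph{Growing Step}
Initially all slots are active and $x_0\equiv1$. For $t=0,\dots,\ell-1$, an active slot $e$ stays active if $(\widetilde Mx_t)(e)<2$, and then it sets $x_{t+1}(e)=fx_t(e)$. All other slots are inactive from then on and keep their values. The \emph{level} of $e$ is the integer $t$ with $x_\ell(e)=f^t$.

\subparagraph{Checking Step}
Compute the true loads $y_t=Mx_t$ for all $t\le\ell$.

\begin{definition}[Faulty Slots]
A slot $e$ is \emph{faulty} if $|(\widetilde Mx_t)(e)-y_t(e)|>1$ for some $t<\ell$, and \emph{sound} otherwise. The vector $x^*$ equals $x_\ell$ on sound slots and $0$ on faulty ones. We put $y^*=Mx^*$.
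\end{definition}

\subparagraph{Rounding Step}
If $v$ has $k\ge1$ sound slots of level $t$, create an item $[v,t]$ of weight $kf^t/d(v)^2$. The items of $v$ thus weigh $\bar x^*(v)/d(v)\le F/d(v)$ in total. Let $A(v)$ be the set of all items of neighbors of $v$. For an item $[v,t]$, let $A^+(v,t)$ consist of those $[w,t']\in A(v)$ that satisfy at least one of the following:
\begin{enumerate}
\item[(i)] $d(w)>Fd(v)$;
\item[(ii)] $t'=0$ and $d(w)\ge d(v)$;
\item[(iii)] $t\ge1$, $t'\le t$, and $d(v)\le Fd(w)$.
\end{enumerate}
Apply Lemma~\ref{lem:round} to all sets $A(v)$ and $A^+(v,t)$. A vertex joins $C$ if one of its items is selected.

\subsection{Analysis}
The vectors $x_t$ depend on $\widetilde M$ in a complicated way. This does not matter, because a norm bound applies to all vectors.

\begin{lemma}\label{lem:faulty}
The number $\phi$ of faulty slots is at most $16m_H/F^5$.
\end{lemma}
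\begin{proof}
Each row and column of $R$ has at most one nonzero entry, so $\|R\|\le F$. From $\widetilde M-M=(P-J)RP+JR(P-J)$ we get $\|\widetilde M-M\|\le2F^{-4}$. Also $\|x_t\|^2\le4m_HF^2$. Therefore
\[
\phi\le\sum_{t<\ell}\|(\widetilde M-M)x_t\|^2\le16\ell m_HF^{-6}\le16m_HF^{-5}.\qedhere
\]
\end{proof}

A sound slot stops growing soon after its true load becomes large. This is what makes $C$ sparse.

\begin{lemma}\label{lem:sparse}
The graph $H[C]$ has arboricity at most $f\log^{17}n$.
\end{lemma}
\begin{proof}
We first bound the weight of $A^+(v,t)$. Under each of (i) and (ii), a neighbor contributes at most $1/d(v)$, so these cases contribute at most $2$ together. For (iii), let $t\ge1$. The vertex $v$ has a sound slot of level $t$, so $y_{t-1}(v)<3$. Since $x_t\le fx_{t-1}$, we get $y_t(v)<3f$. The items $[w,t']$ with $t'\le t$ weigh at most $\bar x_t(w)/d(w)$ in total. When $d(v)\le Fd(w)$, this is exactly the contribution of $w$ to $y_t(v)$ in \eqref{eq:load}. Hence $A^+(v,t)$ weighs at most $3f+2$.

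Now take items $[v,t]$ and $[w,t']$ of adjacent vertices, with $t\ge t'$. We claim that one lies in the set $A^+$ of the other. If $t=0$, then (ii) holds in one direction. If $t\ge1$, then either (iii) holds, or $d(v)>Fd(w)$ and (i) holds with the roles exchanged.

Represent each vertex of $C$ by one of its selected items. By the claim and Lemma~\ref{lem:round}, $H[C]$ has an orientation of out-degree at most $4(3f+3)\log^{15}n$.
\end{proof}

Conversely, a typical undominated vertex has low load although its slots grew to the end. Such vertices cannot span many edges.

\begin{lemma}\label{lem:progress}
The graph $H-N[C]$ has at most $5m_H/F$ edges.
\end{lemma}
\begin{proof}
Call $v$ \emph{bad} if more than half of its slots are faulty, or if $y_\ell(v)-y^*(v)>1/2$. The clouds of the first kind contain at most $2\phi$ slots. The entries of the nonnegative vector $x_\ell-x^*$ sum to at most $F\phi$. The matrix $J$ preserves this sum, and $R$ multiplies it by at most $F$. So the clouds of the second kind contain at most $2F^2\phi$ slots. By Lemma~\ref{lem:faulty}, at most $4F^2\phi\le m_H/F$ edges touch bad vertices.

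Let $U$ be the set of vertices outside $N[C]$ that are not bad, and take $v\in U$. No item of $A(v)$ was selected, so $A(v)$ weighs less than $1/2$. By \eqref{eq:load}, this weight is at least $y^*(v)$. Thus $y^*(v)<1/2$, and $y_t(v)\le y_\ell(v)<1$ for all $t$. Every sound slot of $v$ therefore stays active to the end, which gives $\bar x^*(v)\ge F/2$.

Consequently, each neighbor $w\in U$ of $v$ with $d(w)\le d(v)$ contributes at least $F/(2d(v))$ to $y^*(v)$. There are fewer than $d(v)/F$ such neighbors. Summing over $v\in U$ shows that $H[U]$ has at most $4m_H/F$ edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
The guarantees follow from Lemmas~\ref{lem:sparse} and~\ref{lem:progress}, since $F\ge32$. For the implementation, number the slots by sorting. Each slot computes its row of $P$ locally, and obtains the $F^{O(1)}$ nonzero entries of its row of $\widetilde M$ in $O(1)$ rounds of lookups. Its values $x_0,\dots,x_\ell$ depend only on its radius-$\ell$ out-ball in the digraph of nonzero entries of $\widetilde M$. Graph exponentiation collects these balls in $O(\log2\ell)$ rounds, with $F^{O(\ell)}$ words per slot. All loads $y_t$ are then computed in parallel by aggregation, and all numbers involved are dyadic rationals of $O(\log n)$ bits. Finally, the rounding instance has size $O(m_H\ell^2)$.
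\end{proof}

\subparagraph{Bounding Total Runtime}
We maintain an independent set $S$ and an induced subgraph $H$ that avoids $N[S]$, such that every vertex outside $H$ is within distance two of $S$. Initially $S=\emptyset$ and $H=G$. The following stage preserves this invariant, because $S$ grows only inside $C$ and exactly the closed neighborhood of $C$ leaves $H$.

\begin{algorithm}[h]
\caption{\textsc{Stage}$(\sigma)$, for an integer $\sigma\ge1$}
\begin{algorithmic}
\State $b\gets\lceil\sigma^{3/5}\rceil+4$;\quad $\ell\gets\lceil\sigma^{1/5}\rceil$;\quad $C\gets\emptyset$
\For{$i\gets1,\dots,2\ell$}
  \State $C_i\gets$ the output of Lemma~\ref{lem:batch} on $H$, with parameters $f=2^b$ and $\ell$
  \State $C\gets C\cup C_i$;\quad $H\gets H-N[C_i]$
\EndFor
\State Add an MIS of $G[C]$ to $S$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:stage}
There are constants $c_2,\delta'>0$ such that the following holds for $\sigma\le\delta'\log n$. A stage that starts with $m_H$ edges leaves at most $m_H2^{-\sigma}$ edges. It uses extra space $m_H2^{c_2\sigma}$ and takes $O(\sigma^{1/5}\log\log n+(\log\log n)^3)$ rounds.
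\end{lemma}
\begin{proof}
We have $\sigma\le\ell^2b=O(\sigma)$, so $F^\ell=2^{O(\sigma)}\le n^\delta$ for small $\delta'$. The $2\ell$ batches reduce the number of edges by a factor of at least $F^\ell\ge2^\sigma$. They take $O(\ell\log\log n)$ rounds and extra space $m_H2^{O(\sigma)}$.

No edge joins two different sets $C_i$, so $G[C]$ has arboricity at most $2^b\log^{17}n$. Its isolated vertices join $S$ directly, and it has at most $2m_H$ other vertices. If $\sigma\le(\log\log n)^2$, Lemma~\ref{lem:fgg}(b) finds the MIS in $O((\log\log n)^3)$ rounds.

Otherwise $b\ge\log\log n$, and Lemma~\ref{lem:fgg}(a) reduces the maximum degree to $D=2^{b'}$ with $b\le b'=O(b)$. Complete the MIS by Lemma~\ref{lem:mis} with $s=\lceil\sigma/b'\rceil$, for which $D^s=2^{O(\sigma)}\le n^\delta$. This uses extra space $m_H2^{O(\sigma)}$ and $O((b^2/\sigma+\log\log n)\log\log n)$ rounds. Finally, $b^2/\sigma=O(\sigma^{1/5})$.
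\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
While $H$ has an edge, run a stage with the largest positive integer $\sigma\le\delta'\log n$ such that $m_H2^{c_2\sigma}\le m$. If there is none, use $\sigma=1$. In both cases the global space is $O(n+m)$. At the end, add the remaining vertices of $H$ to $S$. By the invariant, $S$ is a $2$-ruling set.

By Lemma~\ref{lem:stage}, the parameter $\sigma$ doubles or reaches its cap within $O(1)$ stages. At the cap, $O(1)$ stages remove all edges. There are thus $O(\log\log n)$ stages, and their terms $\sigma^{1/5}$ sum to $O(\log^{1/5}n)$. This proves the first bound.

For the second bound, put $a=\log\Delta$. If $a\ge\log^{9/10}n$, the first bound already gives the minimum. Otherwise, by raising the degree bound $\Delta$ if needed, assume $a\ge\log^{3/4}n$. Run the plain peeling with $f=2^{\lceil a^{2/3}\rceil}$, which has $O(a^{1/3})$ steps. Balls of radius $r=\lfloor\delta\log n/a\rfloor$ have size $n^{O(\delta)}$. After collecting them once, we simulate $r$ steps per $O(1)$ rounds, for a total of $O(\log\log n+a^{4/3}/\log n)$ rounds.

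Lemma~\ref{lem:peel} now gives a dominating set of arboricity $2^{O(a^{2/3})}$. Lemma~\ref{lem:fgg}(a) followed by Theorem~\ref{thm:mis} finds an MIS of it in $O((1+a^{4/3}/\log n)\log\log n)$ rounds.
\end{proof}

\section{Deterministic 3- and 4-Ruling Sets in Sublinear MPC}\label{sec:four}
We first treat a subgraph $H$ with $h$ vertices and maximum degree at most $\Delta$, where $\log n\le\Delta\le n^\delta$. Distances are measured in $H$ unless stated otherwise. We build an independent set $S$. At all times, $U$ denotes the set of vertices at distance more than three from $S$.

\begin{definition}[Centers]
Let $D\le2\Delta$ be a power of two. A set $C$ is a set of \emph{$D$-centers} if $C\cap N[S]=\emptyset$, $U\subseteq N[C]$, and $H[C]$ has maximum degree at most $D$.
\end{definition}

The key step uses the centers to rule every part of the graph that grows quickly.

\begin{lemma}\label{lem:growth}
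Given a set of $D$-centers with $D\ge\log n$, one can extend $S$ so that, for every $r$, each ball of radius $r$ in $H[U]$ has at most $(\Delta+1)D^{22r}$ vertices. This takes $O((\log\log n)^2)$ rounds and extra space $h\Delta^{O(1)}$.
\end{lemma}
\begin{proof}
Let $K=D^{11}$. We proceed in two steps.

\emph{Vertices near many centers.} Suppose $u\in U$ has at least $K$ centers within distance three. Greedily choose $D^8$ of them with pairwise distance at least three in $H[C]$. This is possible because each choice excludes at most $D^3$ centers. Give all centers marking probability $1/(2D)$, and associate with $u$ the test
\[
Y=\sum_{c\text{ chosen}}X_c\Big(1-\sum_{z\in N(c)\cap C}X_z\Big).
\]
Its summands involve disjoint sets of marks, and $\E Y\ge D^8/(4D)$. Lemma~\ref{lem:tests}, with $g=D$, $\kappa=D+1$ and $\nu=D^8$, ensures that $Y\ge D^7/4-(D+1)D^5>0$ for all these tests. So each such $u$ has a chosen center that is marked and has no marked neighbor. Add all marked centers without a marked neighbor to $S$. Every vertex still in $U$ now has fewer than $K$ members of $C$ within distance three.

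\emph{Clusters near many clusters.} Assign each $u\in U$ to a member of $C\cap N[u]$. This partitions $U$ into clusters of size at most $\Delta+1$. Two clusters are adjacent if an edge joins them. A cluster $Q$ is \emph{wide} if it is adjacent to at least $K^2$ others. For each wide $Q$, choose exactly $K^2$ adjacent clusters $Q'$. For each of these, pick a vertex $u_{Q,Q'}\in Q$ with a neighbor in $Q'$, and add $K^{-2}$ to its weight. Every wide cluster then has weight one.

Take any $z\in U$. If $u_{Q,Q'}\in N(z)$, then the center of $Q$ is within distance two of $z$, and the center of $Q'$ is within distance three. By the first step, there are fewer than $K^2$ such pairs $(Q,Q')$. Hence $N(z)$ has weight at most one.

Apply Lemma~\ref{lem:round} to the vertices of positive weight, with the wide clusters and the sets $N(z)$, $z\in U$. We obtain a set $Z\subseteq U$ that meets every wide cluster and induces maximum degree at most $8\log^{15}n$. Add an MIS of $H[Z]$ to $S$, using Lemma~\ref{lem:fgg}(b). Any two vertices of a cluster are within distance two, so all wide clusters leave $U$.

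Each remaining cluster is adjacent to fewer than $K^2$ others. A ball of radius $r$ in $H[U]$ therefore meets at most $K^{2r}$ clusters. Apart from the subroutines, we only inspected balls of constant radius, which gives the space bound.
\end{proof}

Under this growth bound, the whole peeling with ratio $f=D^{\Omega(1)}$ can be simulated at once. It produces sparser centers.

\begin{lemma}\label{lem:three}
A $3$-ruling set of $H$ can be computed in $O((\log\log n)^3)$ rounds with extra space $h\Delta^{O(1)}$.
\end{lemma}
\begin{proof}
Start with $S=\emptyset$ and $C=V(H)$, and let $D$ be $\Delta$ rounded up to a power of two. While $D>\log^{72c_0}n$, do the following.

Apply Lemma~\ref{lem:growth}. Put $f=\lfloor D^{1/(4c_0)}\rfloor\ge\log^{17}n$. The plain peeling of $H[U]$ has $\ell=O(\log\Delta/\log D)$ steps. Balls of radius $2\ell$ in $H[U]$ have at most $(\Delta+1)D^{44\ell}=\Delta^{O(1)}$ vertices, so graph exponentiation computes the peeling in $O(\log\log n)$ rounds. Lemma~\ref{lem:peel} gives a dominating set $C'\subseteq U$ of $H[U]$ with arboricity at most $f^2$.

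By Lemma~\ref{lem:fgg}(a), find an independent set $I\subseteq C'$ such that $C'\setminus N[I]$ induces maximum degree at most $f^{2c_0}\le\sqrt D$. Add $I$ to $S$. Every vertex dominated by $C'\cap N[I]$ leaves $U$. Thus $C'\setminus N[I]$ is a new set of centers, with parameter $\sqrt D$ rounded up to a power of two.

The loop ends after $O(\log\log n)$ iterations of $O((\log\log n)^2)$ rounds each. Then add an MIS of the current centers to $S$, using Lemma~\ref{lem:fgg}(b). This empties $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The claim on $3$-ruling sets is Lemma~\ref{lem:three} with $H=G$ and degree bound $\max\{\Delta,\log n\}$.

For general graphs, modify \textsc{Stage}$(\sigma)$ as follows. Run a single batch with $\ell=1$ and $f=2^{2\sigma+3}$. It reduces the number of edges by a factor of at least $2^\sigma$, and returns a set $C$ of arboricity at most $f\log^{17}n$. Then add a $3$-ruling set of $G[C]$ to $S$, taking its isolated vertices directly. If $\sigma\le\log\log n$, obtain this set from Lemma~\ref{lem:fgg}(b). Otherwise, reduce the maximum degree to $2^{O(\sigma)}$ by Lemma~\ref{lem:fgg}(a), and apply Lemma~\ref{lem:three} to the rest.

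Every vertex removed from the current graph is within distance four of $S$. For a small enough cap $\delta'\log n$ on $\sigma$, a stage takes $O((\log\log n)^3)$ rounds and extra space $m_H2^{O(\sigma)}$. The schedule in the proof of Theorem~\ref{thm:main}, with $c_2$ adjusted, finishes after $O(\log\log n)$ stages in global space $O(n+m)$.
\end{proof}

\end{document}
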